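\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newcommand\pow{\mathcal{P}}
\newcommand\calC{\mathcal{C}}
\newcommand\calI{\mathcal{I}}
\newcommand\calJ{\mathcal{J}}
\newcommand\calK{\mathcal{K}}
\newcommand\calL{\mathcal{L}}
\newcommand\ZFC{\mathsf{ZFC}}
\newcommand\dom{\operatorname{dom}}
\newcommand\id{\mathrm{id}}
\newcommand\rs{\mathbin{\upharpoonright}}
\newcommand\eps{\varepsilon}
\newcommand\pair[2]{\langle#1,#2\rangle}

\theoremstyle{plain}
\newtheorem*{introthm}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[subsection]
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Rigidity Conjecture]
      {The Rigidity Conjecture and isomorphisms of Borel quotients}
\author{Claude}
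\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in $\ZFC$, two $F_\sigma$ P-ideals on~$\omega$ whose quotient
algebras are isomorphic although the ideals are not, even after restriction
to positive sets.
This refutes Farah's Rigidity Conjecture.

We also obtain an $F_\sigma$ P-ideal whose quotient has an automorphism with a
continuous lifting but without a lifting that is a Boolean homomorphism.
\end{abstract}

\maketitle

\section*{Introduction}

Farah's Rigidity Conjecture concerns the Boolean algebras $\pow(\omega)/\calI$,
where $\calI$ is a Borel ideal.
Two ideals are Rudin--Keisler isomorphic if, after a member of each has been
discarded from~$\omega$, some bijection carries one to the other.
Such a bijection induces an isomorphism of the quotients, and isomorphisms
that arise in this way are called trivial.
The conjecture, see \cite{FaAQ,FaLuzin,FaRC}, predicts the following.
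\begin{quote}
Under a suitable forcing axiom, Borel ideals with isomorphic quotients are
Rudin--Keisler isomorphic, and every isomorphism between their quotients is
trivial.
\end{quote}

Some axiom is needed, because the Continuum Hypothesis makes all quotients by
$F_\sigma$~ideals isomorphic~\cite{JK}.
The model for the conjecture is Shelah's theorem~\cite{Sh} that consistently all
automorphisms of $\pow(\omega)/\mathit{fin}$ are trivial, a conclusion later
derived from forcing axioms in~\cite{ShSt,Ve}.

The known cases are proved in two steps.
First the axiom is used to give the isomorphism a continuous lifting; this can
be done for all analytic P-ideals and all $F_\sigma$~ideals
\cite{FaAQ,FaLuzin}.
Then an argument in~$\ZFC$ turns that lifting into a map on~$\omega$.
The second step is available for non-pathological analytic P-ideals, those
given by a submeasure that is a supremum of measures~\cite{FaAQ}, and for
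further classes found by Kanovei and Reeken~\cite{KR}.
A typical outcome is

\begin{introthm}[\cite{FaAQ}]
Assume $\mathsf{OCA}$ and $\mathsf{MA}$.
Two analytic P-ideals, one of which is non-pathological, have isomorphic
quotients if and only if they are Rudin--Keisler isomorphic.
\end{introthm}

For homomorphisms the second step can fail: Farah \cite{FaCAL,FaAQ} found a
homomorphism into a quotient by an analytic P-ideal that has a continuous
lifting and is not induced by any map on~$\omega$.
The conjecture, however, needs the second step for isomorphisms only.

\begin{question}
Must an isomorphism between Borel quotients be trivial if it has a continuous
lifting?
\end{question}

The survey~\cite{FGVV} gives a recent account of these lifting problems; we know
of no earlier answer to this one.
We show that the answer is negative, and that both assertions of the conjecture
are refutable in~$\ZFC$.

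\begin{mainthm}
There are tall $F_\sigma$ P-ideals $\calI$ and $\calJ$ on~$\omega$ such that
\begin{enumerate}
\item some homeomorphism of $\pow(\omega)$ induces an isomorphism from
      $\pow(\omega)/\calI$ onto $\pow(\omega)/\calJ$;
\item if $A\notin\calI$ then $\calI\rs A$ is not isomorphic to any restriction
      of~$\calJ$; in particular $\calI$ and~$\calJ$ are not Rudin--Keisler
      isomorphic;
\item the quotient by $\calI\oplus\calJ$ has a nowhere trivial automorphism that
      has a continuous lifting, but no lifting that is a Boolean homomorphism.
\end{enumerate}
\end{mainthm}

Our argument has a parallel in the work of Chodounsk\'y, Dow, Hart and de~Vries~\cite{CDHV}
on the Katowice problem.
They shift $\mathbb{Z}\times\omega_1$ along its rows and conjugate the shift by
a hypothetical isomorphism.
The rows are invariant, so a map that induced the conjugate would have to
respect them, and this leads to a contradiction.
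We too move sets along invariant rows and confine a supposed inducing map before
refuting it.
Our rows are finite, and the isomorphism has to be built rather than assumed.
To build it we let the permutation applied to a row depend on the part of the
set that lies in earlier rows.

Two ideas are borrowed.
Designing a submeasure so that the defects of a given map become small is the
method of Farah's example mentioned above.
Working in levels, each indexed by the possible data on the previous ones, was
suggested by the constructions of Haight~\cite{Ha} and Ruzsa~\cite{Ru} of sets
with many differences and few sums.

Section~\ref{sec:prelim} fixes terminology and records two finite lemmas.
Section~\ref{sec:finite} contains the main construction, which takes place on a
finite set, and in Section~\ref{sec:main} we put infinitely many such sets
together to prove the Main Theorem.
Section~\ref{sec:question} has some variations and a question.

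\section{Preliminaries}\label{sec:prelim}

\subsection{Ideals and liftings}

Our ideals are proper and contain the finite sets, and $\pow(\omega)$ carries
the topology of the Cantor set.
An ideal~$\calI$ is a \emph{P-ideal} if any countably many of its members are
contained, modulo finite sets, in a single member.
It is \emph{tall} if every infinite set has an infinite subset in~$\calI$.
Sets not in~$\calI$ are \emph{positive}.

We write $\calI\rs A=\calI\cap\pow(A)$.
An \emph{isomorphism} from $\calI\rs A$ to $\calJ\rs B$ is a bijection
$e:A\to B$ such that $C\in\calI$ iff $e[C]\in\calJ$, for all $C\subseteq A$.
It is a \emph{Rudin--Keisler isomorphism} if also $\omega\setminus A\in\calI$
and $\omega\setminus B\in\calJ$.
The ideal $\calI\oplus\calJ$ on $\omega\times2$ consists of the sets
$(A\times\{0\})\cup(B\times\{1\})$ with $A\in\calI$ and $B\in\calJ$.

A \emph{lifting} of an isomorphism~$\Phi$ between two quotients is a map~$F$
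between the power sets with $\Phi([A])=[F(A)]$ for all~$A$.
We call $\Phi$ \emph{nowhere trivial} if there is no injective map~$e$, defined
on a positive set~$A$, such that $\Phi([C])=[e[C]]$ for all $C\subseteq A$.

A \emph{submeasure} on a finite set is a monotone and subadditive real-valued
function on its power set that vanishes at~$\emptyset$.
If $\omega$ is partitioned into finite sets~$X_n$ with submeasures~$\varphi_n$,
and $\varphi_n(X_n)\ge1$ for all~$n$, then
\[
\Bigl\{A:\sum_n\varphi_n(A\cap X_n)<\infty\Bigr\}
\]
is an ideal.
It is $F_\sigma$ because the sum is lower semicontinuous in~$A$.
It is a P-ideal: given members~$A_i$, remove a finite set from~$A_i$ to bring
its sum below~$2^{-i}$, and take the union.

\subsection{Two finite lemmas}

The first lemma says that a few sets cannot pin down the harmonic measure on a
long interval.

\begin{lemma}\label{lem:shift}
Let $Z=\{1,\dots,m\}$, let $h=\sum_{z\in Z}1/z$, and let $\mu$ be the
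probability measure on~$Z$ with $\mu(\{z\})=1/(hz)$.
For every family~$\calC$ of at most $K$ subsets of~$Z$ there are a
permutation~$g$ of~$Z$ and a set $V\subseteq Z$ such that
\[
g[C]=C\text{ for all }C\in\calC,\qquad V\cup g[V]=Z,\qquad \mu(V)\le2^K/h.
\]
\end{lemma}

\begin{proof}
The family $\calC$ cuts $Z$ into at most $2^K$ atoms.
Let $P=\{z_1<\dots<z_a\}$ be one of them and put $b=\lceil a/2\rceil$.
On~$P$ let $g$ be the cyclic shift $z_i\mapsto z_{i+b}$, with indices taken
modulo~$a$, and let $V\cap P$ consist of the $b$ largest points of~$P$.
The shift sends these to the $b$ smallest points, so $P\subseteq V\cup g[V]$.
Every point of $V\cap P$ is at least $a-b+1\ge b$, so $\mu(V\cap P)\le1/h$.
\end{proof}

A sequence of sets is a \emph{$\Delta$-system} with \emph{root}~$R$ if any two
terms with distinct indices have intersection~$R$.
We need the finite $\Delta$-system lemma of Erd\H{o}s and Rado.

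\begin{lemma}[\cite{ER}]\label{lem:delta}
For all natural numbers $s$ and $q$ there is a natural number~$M$ such that
every sequence of $M$~sets of size at most~$s$ has a subsequence of length~$q$
that is a $\Delta$-system.
\end{lemma}

The terms need not be distinct, as one can add a new point to each of them.

\section{An approximate isomorphism}\label{sec:finite}

Throughout this section $k\ge2$ and $t\ge0$ are fixed integers and $\eps=1/k$.
We construct a finite set~$X$, two submeasures on it, and a bijection~$F$
of~$\pow(X)$ that nearly preserves the Boolean operations and nearly carries one
submeasure to the other.
The number~$t$ will later count the points used in previous constructions.

We choose the following, in the order given; they depend on~$k$ only.
\begin{itemize}
\item Put $K=3^k$ and $\eta=1/(2K)$.
\item Take $Z=\{1,\dots,m\}$ and $\mu$ as in Lemma~\ref{lem:shift}, with $m$ so
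      large that $2^K/h\le\eta$.
      Call $V\subseteq Z$ \emph{light} if $\mu(V)\le\eta$.
      Singletons are light.
\item Let $\Lambda$ be the set of \emph{labels}: pairs $\pair gV$ in which $g$
      is a permutation of~$Z$ and $V$ is light.
\item Put $p=|\Lambda|^{-K}$, and $\delta_r=(p/4)^{k+1-r}$ for $1\le r\le k$.
      Thus $\delta_{r+1}=4\delta_r/p$ and $\delta_k<p$.
\item Take an integer $N$ with $|\Lambda|/(p^2N)\le\delta_1$.
\item Let $M$ be given by Lemma~\ref{lem:delta} for $s=K(K+2)$ and
      $q=2^{K+1}N+K$.
\end{itemize}

\subsection{Rows, bundles and levels}

Our set will be $X=Z\times(L_0\cup\dots\cup L_K)$, where the~$L_j$ are disjoint
finite sets.
For $y\in L_j$ we call $Z\times\{y\}$ a \emph{row} of \emph{level}~$j$.
For $A\subseteq X$ and $0\le j\le K+1$ we write
\[
A_y=\{z:\pair zy\in A\}
\qquad\text{and}\qquad
A\rs j=A\cap\Bigl(Z\times\bigcup_{i<j}L_i\Bigr).
\]

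We define the $L_j$ by recursion.
Once $X\rs j$ is known, let $\Sigma_j$ be the set of \emph{all} functions
$\sigma:\pow(X\rs j)\to\Lambda$.
Run through $\Sigma_j$ in some order, choose for each~$\sigma$ a new finite
set~$Y_\sigma$, and let $L_j=\bigcup_{\sigma\in\Sigma_j}Y_\sigma$.
The sets $Z\times Y_\sigma$ are the \emph{bundles}; we order them as they were
created.
We take $Y_\sigma$ so large that $|Y_\sigma|\ge M$ and
$\delta_1|Y_\sigma|\ge t_\sigma$, where $t_\sigma$ is $t$ plus the number of
points in all earlier bundles.
A subset of~$X$ is \emph{thin} if it has at most $t_\sigma$ points in
$Z\times Y_\sigma$, for every~$\sigma$.

Define $F:\pow(X)\to\pow(X)$ as follows.
If $\sigma\in\Sigma_j$ and $y\in Y_\sigma$ then
\[
F(A)_y=g[A_y],\qquad\text{where }\sigma(A\rs j)=\pair gV.
\]
The second coordinate of a label will not be used until
Subsection~\ref{sub:maps}.

\begin{claim}\label{cl:F}
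The map $F$ is a bijection and it fixes every union of rows.
If $y\in L_j$ then $F(A)_y$ depends only on $A\rs(j+1)$.
\end{claim}

\begin{proof}
The last two assertions are immediate.
If $A\neq B$, let $j$ be the first level on which they differ.
Then $A\rs j=B\rs j$, so in each row of level~$j$ one permutation is applied to
both sets, and $F(A)\neq F(B)$.
As $\pow(X)$ is finite, $F$ is also onto.
\end{proof}

Let $T\subseteq\pow(X)$.
We say that $y$ is \emph{$T$-coherent} if there is a single permutation~$\tau$
of~$Z$ such that $F(C)_y=\tau[C_y]$ for all $C\in T$.
Let $D(T)$ be the union of the rows $Z\times\{y\}$ for which $y$ is not
$T$-coherent.
Outside~$D(T)$ the members of~$T$ and their images under~$F$ satisfy the same
Boolean relations, row by row.

\subsection{Small sets}

We give $L_j$ a probability measure~$P_j$: choose $\sigma\in\Sigma_j$ uniformly,
and then $y\in Y_\sigma$ uniformly.
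Note that the values of~$\sigma$ are independent and uniformly distributed
in~$\Lambda$.

Let $1\le r\le k$.
A set $A\subseteq X$ is \emph{$r$-small} if there is a family
$T\subseteq\pow(X)$ with $|T|\le3^r$ such that
\begin{equation}\label{eq:small}
P_j\bigl\{y: y\text{ is $T$-coherent and }\mu(A_y)>3^r\eta\bigr\}\le\delta_r
\end{equation}
for all levels~$j$, with at most $3^r$ exceptions.
Inequality~\eqref{eq:small} persists when $T$ is enlarged, and when the
numbers~$\mu(A_y)$ are decreased.

\begin{claim}\label{cl:onesmall}
The following sets are $1$-small:
\begin{enumerate}
\item[(a)] every set all of whose sections $A_y$ are light;
\item[(b)] the union of the rows that meet a given thin set;
\item[(c)] the set $D(T)$, whenever $|T|\le3$.
\end{enumerate}
\end{claim}

\begin{proof}
For (a) and (b) use the empty family; in case~(b) the rows in question make up
a fraction at most~$\delta_1$ of each bundle.
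For (c) use $T$ itself.
\end{proof}

\begin{claim}\label{cl:union}
If $r<k$, if $A'$ and $A''$ are $r$-small, and if
$\mu(A_y)\le\mu(A'_y)+\mu(A''_y)$ for all~$y$, then $A$ is $(r+1)$-small.
In particular $r$-small sets are $(r+1)$-small.
\end{claim}

\begin{proof}
Take the union of the two families and the union of the two sets of exceptional
levels, and note that $2\cdot3^r\le3^{r+1}$ and $2\delta_r\le\delta_{r+1}$.
\end{proof}

\begin{claim}\label{cl:big}
The set $X$ is not $r$-small for any $r\le k$.
\end{claim}

\begin{proof}
Let $|T|\le K$ and let $j$ be any level.
With probability at least~$p$ we have $\sigma(C\rs j)=\pair\id\emptyset$ for
all $C\in T$, and then every $y\in Y_\sigma$ is $T$-coherent.
Since $p>\delta_r$ and $\mu(Z)=1>3^r\eta$, inequality~\eqref{eq:small} fails
for~$X$ at all $K+1$ levels.
\end{proof}

\subsection{Two submeasures}

Put $\varphi(\emptyset)=0$.
For nonempty~$A$ let $\varphi(A)=r\eps$, where $r$ is least such that $A$ is
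$r$-small, and let $\varphi(A)=1$ if there is no such~$r$.

\begin{claim}\label{cl:phi}
We have $\varphi(X)=1$.
If $\mu(A_y)\le\mu(A'_y)+\mu(A''_y)$ for all~$y$ then
$\varphi(A)\le\varphi(A')+\varphi(A'')$.
In particular $\varphi$ is a submeasure.
\end{claim}

\begin{proof}
The first statement is Claim~\ref{cl:big}.
If $A''$, say, is empty then $A$ is $r$-small whenever $A'$ is, and empty
whenever $A'$ is.
So assume both sets are nonempty, and let $r\eps$ be the larger of
$\varphi(A')$ and~$\varphi(A'')$; the sum of the two is at least $(r+1)\eps$.
If $r=k$ this exceeds~$1$, and if $r<k$ we apply Claim~\ref{cl:union}.
\end{proof}

We transport $\varphi$ along~$F$ by setting
\[
\psi(B)=\inf\Bigl\{\sum_{i=1}^l\bigl(\varphi(A_i)+\eps\bigr):
   l\ge0,\ B\subseteq F(A_1)\cup\dots\cup F(A_l)\Bigr\}.
\]
It is clear that $\psi$ is a submeasure.

\begin{claim}\label{cl:psi}
For all $A\subseteq X$ we have $\varphi(A)\le\psi(F(A))\le\varphi(A)+\eps$.
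\end{claim}

\begin{proof}
Only the first inequality needs proof, and we may assume $A\neq\emptyset$.
Let $F(A)\subseteq F(A_1)\cup\dots\cup F(A_l)$, so that $l\ge1$, and put
$S_i=A_1\cup\dots\cup A_i$.
Let $W$ be the union of $D(\{A,S_l\})$ and the $l-1$ sets
$D(\{S_i,A_{i+1},S_{i+1}\})$, where $1\le i<l$.
By Claim~\ref{cl:onesmall} we have $\varphi(W)\le l\eps$.
In a row outside~$W$ we have
$F(A)_y\subseteq\bigcup_iF(A_i)_y=F(S_l)_y$, and hence $A_y\subseteq(S_l)_y$.
So $A\subseteq S_l\cup W$ and $\varphi(A)\le\sum_i\varphi(A_i)+l\eps$.
\end{proof}

\begin{claim}\label{cl:defect}
Both $\varphi$ and $\psi$ are at most $2\eps$ on thin sets, and on all sets of
the forms
\[
F(A\cup B)\mathbin\triangle\bigl(F(A)\cup F(B)\bigr)
\qquad\text{and}\qquad
F(X\setminus A)\mathbin\triangle\bigl(X\setminus F(A)\bigr).
\]
\end{claim}

\begin{proof}
The displayed sets lie in $D(\{A,B,A\cup B\})$ and $D(\{A,X\setminus A\})$
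respectively.
So by Claim~\ref{cl:onesmall} each set in question is contained in a $1$-small
union of rows,~$W$.
Now $\varphi(W)\le\eps$ and $\psi(W)=\psi(F(W))\le2\eps$.
\end{proof}

\subsection{Maps that preserve bundles}\label{sub:maps}

A partial map~$e$ \emph{preserves bundles} if $x$ and $e(x)$ lie in the same
bundle for all $x\in\dom e$.
It need not be injective.
The following proposition is the heart of the paper.

\begin{proposition}\label{prop:key}
Let $e$ be a partial map from $X$ to $X$ that preserves bundles.
Then there is a set $C\subseteq X$ such that
\[
\psi(C)\le2\eps
\qquad\text{and}\qquad
\varphi(\dom e)\le\varphi(e^{-1}[C])+2\eps.
\]
\end{proposition}

The proof takes up the rest of this section.

\subsubsection*{The candidates}

Choose distinct points $y_i\in L_0$, for $i<M$, and define sets $B_i$ level by
level.
Start with $B_i\rs1=\{\pair m{y_i}\}$.
For $j\ge1$ and $\sigma\in\Sigma_j$ let
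\[
B_i\cap(Z\times Y_\sigma)=V\times Y_\sigma,
\qquad\text{where }\sigma(B_i\rs j)=\pair gV.
\]
With the same notation we then have
\begin{equation}\label{eq:FB}
F(B_i)\cap(Z\times Y_\sigma)=g[V]\times Y_\sigma.
\end{equation}
All sections of~$B_i$ are light, so $\varphi(B_i)\le\eps$ and
$\psi(F(B_i))\le2\eps$.
We show that one of the sets~$F(B_i)$ will serve as~$C$.

Put $G_i=e^{-1}[F(B_i)]$ and define the integer $r\ge1$ by
$\max_i\varphi(G_i)=(r-1)\eps$.
We must prove that $\varphi(\dom e)\le(r+1)\eps$.
This is clear if $r\ge k$, so assume $r<k$.
Then every $G_i$ is $r$-small, and it suffices to prove that $\dom e$ is
$(r+1)$-small.

For each~$i$ take a family that witnesses that $G_i$ is $r$-small, add $B_i$ to
it, and call the result~$T_i$.
Then $|T_i|\le3^r+1\le3^{r+1}\le K$, and \eqref{eq:small} holds for $G_i$
and~$T_i$ at all but at most $3^r$ levels.

\subsubsection*{A $\Delta$-system}

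Consider the trees
\[
\widehat T_i=\{\pair j{C\rs j}:C\in T_i,\ 0\le j\le K+1\}.
\]

\begin{claim}\label{cl:delta}
There are a set $H$ of $N$ indices and a set $E$ of at most $3^{r+1}$ levels,
with $0\in E$, such that $\langle\widehat T_i:i\in H\rangle$ is a
$\Delta$-system, with root~$R$ say, and for all $i\in H$ and all levels
$j\notin E$:
\begin{enumerate}
\item[(a)] inequality \eqref{eq:small} holds for $G_i$ and $T_i$ at level~$j$;
\item[(b)] $\pair j{B_i\rs j}\notin R$;
\item[(c)] if $C\in T_i$ and $\pair j{C\rs j}\in R$ then
           $\pair{j+1}{C\rs(j+1)}\in R$.
\end{enumerate}
\end{claim}

\begin{proof}
Each tree has at most $K(K+2)$ nodes.
By the choice of~$M$ there are $2^{K+1}N+K$ indices whose trees form a
$\Delta$-system.
Its root~$R$ is the intersection of two of the trees.
Therefore it contains $\pair0\emptyset$, it has at most $K$ nodes with any given
first coordinate, and it contains $\pair j{c\rs j}$ whenever it
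contains~$\pair{j+1}c$.

The nodes $\pair1{B_i\rs1}$ are distinct, so at most $K$ of them lie in~$R$.
Discard the corresponding indices.
The remaining ones satisfy~(b) for all $j\ge1$.

Say that $C$ \emph{exits} at~$j$ if $\pair j{C\rs j}\in R$ and
$\pair{j+1}{C\rs(j+1)}\notin R$.
A set exits at no more than one level, and $B_i$ exits at~$0$.
Let $E_i$ consist of the levels where (a) fails for~$i$ and the levels where
some member of~$T_i$ exits.
Then $0\in E_i$ and $|E_i|\le3^r+(3^r+1)\le3^{r+1}$.
There are $2^{K+1}$ sets of levels, so $N$ of the remaining indices have the
same set~$E_i$; this is~$E$.
\end{proof}

Fix one index in~$H$ and let $T$ be its family.
We shall see that $T$ witnesses that $\dom e$ is $(r+1)$-small, with exceptional
levels in~$E$.
From now on $j\notin E$ is a fixed level; note that $j\ge1$.

\subsubsection*{Typical rows}

For $i\in H$ put
\begin{align*}
Q_i&=\{C\rs j:C\in T_i,\ \pair j{C\rs j}\notin R\},\\
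U_i&=\{y\in L_j:y\text{ is $T_i$-coherent and }\mu((G_i)_y)>3^r\eta\}.
\end{align*}
The $Q_i$ are pairwise disjoint subsets of $\pow(X\rs j)$ of size at most~$K$,
and $B_i\rs j\in Q_i$.
Also $P_j(U_i)\le\delta_r$.

We say that $\sigma\in\Sigma_j$ \emph{assigns} the label~$\lambda$ to~$i$ if
$\sigma$ is constant on~$Q_i$ with value~$\lambda$.
A point $y\in Y_\sigma$ is \emph{typical} if for every label~$\lambda$ there is
an $i\in H$ such that $\sigma$ assigns $\lambda$ to~$i$ and $y\notin U_i$.

\begin{claim}\label{cl:typical}
The points of $L_j$ that are not typical form a set of $P_j$-measure at
most~$\delta_{r+1}$.
\end{claim}

\begin{proof}
Fix~$\lambda$.
The $N$ events ``$\sigma$ assigns $\lambda$ to~$i$'' are independent, and each
has probability at least~$p$.
The number of them that occur has mean at least~$pN$ and variance at
most~$N/4$.
By Chebyshev's inequality this number is less than $pN/2$ with probability at
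most $1/(p^2N)$.
Hence, outside an event of probability at most $|\Lambda|/(p^2N)\le\delta_1$,
every label is assigned to at least $pN/2$ indices.

The expected number of $i\in H$ with $y\in U_i$ is at most $N\delta_r$.
By Markov's inequality there are fewer than $pN/2$ such~$i$, outside an event
of probability at most $2\delta_r/p$.

A point that avoids both events is typical, and
$\delta_1+2\delta_r/p\le4\delta_r/p=\delta_{r+1}$.
\end{proof}

\subsubsection*{The final estimate}

\begin{claim}\label{cl:row}
If $y\in L_j$ is typical and $T$-coherent then
$\mu((\dom e)_y)\le2\cdot3^r\eta$.
\end{claim}

\begin{proof}
Say $y\in Y_\sigma$, and let $\tau$ witness that $y$ is $T$-coherent.
Apply Lemma~\ref{lem:shift} to the family $\{C_y:C\in T\}$ to get a
permutation~$g$ and a light set~$V$.
Since $g$ leaves each of these sections invariant, $\tau\circ g$ also witnesses
that $y$ is $T$-coherent.

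Let $\pi$ be either $\tau$ or $\tau\circ g$.
As $y$ is typical there is an index $i=i(\pi)$ in~$H$ such that $\sigma$ assigns
$\pair\pi V$ to~$i$ and $y\notin U_i$.
We check that $\pi$ witnesses that $y$ is $T_i$-coherent.
Let $C\in T_i$.
If $C\rs j\in Q_i$ then $F(C)_y=\pi[C_y]$ by the definition of~$F$.
Otherwise $\pair j{C\rs j}\in R$, and so $\pair{j+1}{C\rs(j+1)}\in R$ by
Claim~\ref{cl:delta}(c).
The root is contained in the tree of~$T$, so some $C'\in T$ satisfies
$C'\rs(j+1)=C\rs(j+1)$.
By Claim~\ref{cl:F},
\[
F(C)_y=F(C')_y=\pi[C'_y]=\pi[C_y].
\]

Thus $y$ is $T_i$-coherent, and $y\notin U_i$ now gives
$\mu((G_i)_y)\le3^r\eta$.
Moreover $\sigma(B_i\rs j)=\pair\pi V$, so by~\eqref{eq:FB} the set $F(B_i)$
contains $\pi[V]\times Y_\sigma$.

Finally, $\tau[V]\cup\tau[g[V]]=Z$.
Hence $F(B_{i(\tau)})$ and $F(B_{i(\tau\circ g)})$ together cover the
bundle~$Z\times Y_\sigma$.
Because $e$ preserves bundles, every point of $\dom e$ in this bundle belongs to
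$G_{i(\tau)}$ or to~$G_{i(\tau\circ g)}$.
So $(\dom e)_y$ is covered by two sets of measure at most~$3^r\eta$.
\end{proof}

By Claims \ref{cl:typical} and~\ref{cl:row}, for every $j\notin E$ we have
\[
P_j\bigl\{y:y\text{ is $T$-coherent and }\mu((\dom e)_y)>3^{r+1}\eta\bigr\}
\le\delta_{r+1}.
\]
Both $|T|$ and $|E|$ are at most $3^{r+1}$, so $\dom e$ is $(r+1)$-small.
This proves Proposition~\ref{prop:key}.\qed

\section{A non-trivial isomorphism}\label{sec:main}

\subsection{The ideals}

Carry out the construction of Section~\ref{sec:finite} for $n=0,1,2,\dots$ in
turn, with $k=2^{n+1}$ and with $t$ the total number of points used so far.
We obtain disjoint finite sets~$X_n$, with their $F_n$, $\mu_n$, $\varphi_n$,
$\psi_n$ and $\eps_n=2^{-n-1}$.
Identify $\bigcup_nX_n$ with~$\omega$ and define
\[
\calI=\Bigl\{A:\sum_n\varphi_n(A\cap X_n)<\infty\Bigr\},
\qquad
\calJ=\Bigl\{A:\sum_n\psi_n(A\cap X_n)<\infty\Bigr\}.
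\]
Since $\psi_n(X_n)\ge\varphi_n(X_n)=1$, these are $F_\sigma$ P-ideals.
For $S\subseteq\omega$ the set $X_S=\bigcup_{n\in S}X_n$ belongs to either of
them only when $S$ is finite.

The bundles of all the $X_n$ together form a sequence of type~$\omega$.
Call $A\subseteq\omega$ \emph{thin} if it has no more points in any bundle than
there are points in all earlier bundles.
This means that every $A\cap X_n$ is thin in the previous sense, so by
Claim~\ref{cl:defect} thin sets belong to $\calI\cap\calJ$.
Every infinite set has an infinite thin subset, so both ideals are tall.

From now on $F$ denotes the map $A\mapsto\bigcup_nF_n(A\cap X_n)$.
It is a product of permutations of the finite sets~$\pow(X_n)$, and hence a
homeomorphism of~$\pow(\omega)$.
The next claim is part~(1) of the Main Theorem.

\begin{claim}\label{cl:iso}
The map $F$ induces an isomorphism
$\Phi:\pow(\omega)/\calI\to\pow(\omega)/\calJ$.
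\end{claim}

\begin{proof}
Recall that $\sum_n\eps_n<\infty$.
By Claim~\ref{cl:defect} the map $A\mapsto[F(A)]$ is a Boolean homomorphism from
$\pow(\omega)$ to $\pow(\omega)/\calJ$.It is onto because $F$ is, and by Claim~\ref{cl:psi} its kernel is~$\calI$.
\end{proof}

\subsection{Restrictions of the ideals}

\begin{claim}\label{cl:nomap}
Let $e$ be a partial map on~$\omega$ that preserves bundles.
If $e^{-1}[C]\in\calI$ for all $C\in\calJ$ then $\dom e\in\calI$.
\end{claim}

\begin{proof}
Apply Proposition~\ref{prop:key} to the restriction of~$e$ to~$X_n$ to get
$C_n\subseteq X_n$.
The set $C=\bigcup_nC_n$ is in~$\calJ$, so $e^{-1}[C]\in\calI$.
Now sum the inequalities
\[
\varphi_n(\dom e\cap X_n)\le\varphi_n(e^{-1}[C]\cap X_n)+2\eps_n.
\qedhere
\]
\end{proof}

\begin{claim}\label{cl:bundles}
Let $\calK$ and $\calL$ be ideals that contain all thin sets, and let $e$ be an
isomorphism from $\calK\rs A$ to~$\calL\rs B$.
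Then the set of points that $e$ moves to a different bundle belongs to~$\calK$.
\end{claim}

\begin{proof}
The set of points moved to an earlier bundle is thin, because $e$ is injective.
The set of points moved to a later bundle has a thin image; that image is
in~$\calL$, so the set itself is in~$\calK$.
\end{proof}

Suppose now that $e$ is an isomorphism from $\calI\rs A$ to some $\calJ\rs B$.
By Claim~\ref{cl:bundles} the points that change bundle form a member
of~$\calI$, and by Claim~\ref{cl:nomap} so do the other points of~$A$.
Hence $A\in\calI$, which proves part~(2).

\subsection{A non-trivial automorphism}

Interchanging the two copies of~$\omega$ is a trivial automorphism of the
quotient by $\calI\oplus\calI$.
As in~\cite{CDHV}, we conjugate it by the isomorphism at hand, here
$\id\times\Phi$.
The result is the automorphism
\[
\Theta(a,b)=\pair{\Phi^{-1}(b)}{\Phi(a)}
\]
of $\pow(\omega)/\calI\times\pow(\omega)/\calJ$, which is the quotient by
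$\calI\oplus\calJ$.
It has the continuous lifting $\pair AB\mapsto\pair{F^{-1}(B)}{F(A)}$.
The following two claims complete the proof of part~(3).

\begin{claim}
The automorphism $\Theta$ is nowhere trivial.
\end{claim}

\begin{proof}
Suppose an injective map~$e$ induces $\Theta$ on a positive set.
We may assume that this set lies in one copy of~$\omega$ and, after removing a
member of the ideal, that its image lies in the other.
Then $e$ or its inverse is an isomorphism that is excluded by part~(2).
\end{proof}

\begin{claim}
No lifting of $\Theta$ is a Boolean homomorphism.
\end{claim}

\begin{proof}
Suppose there is such a lifting.
Apply it to subsets of the second copy of~$\omega$ and intersect the values with
the first copy.
This gives a lifting $G:\pow(\omega)\to\pow(\omega)$ of~$\Phi^{-1}$ that
preserves $\emptyset$, $\cup$ and~$\cap$.
For each $x\in G(\omega)$ the family $u_x=\{C:x\in G(C)\}$ is then an
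ultrafilter.

Let $S$ range over an uncountable almost disjoint family of infinite sets.
A free ultrafilter contains at most one of the sets~$X_S$, so we can fix $S$
such that $X_S$ belongs to no free~$u_x$.
Put $A=G(X_S)$.
Since $F$ fixes~$X_S$ we have $A\notin\calI$.
For $x\in A$ the ultrafilter~$u_x$ is principal, say at~$e(x)$.
Then $e^{-1}[C]=G(C)\cap A$, and so
\begin{equation}\label{eq:lift}
e^{-1}[C]\mathbin\triangle\bigl(F^{-1}(C)\cap A\bigr)\in\calI
\qquad\text{for all }C\subseteq\omega.
\end{equation}
In particular $e^{-1}[C]\in\calI$ whenever $C\in\calJ$.

Let $A^+$ and $A^-$ be the sets of points of~$A$ that $e$ moves to a later
bundle and to an earlier bundle, respectively.
By Claim~\ref{cl:nomap} we have $A\setminus(A^+\cup A^-)\in\calI$.
The set $e[A^+]$ is thin, hence in~$\calJ$, and so $A^+\in\calI$.

The map $e$ need not be injective, so for $A^-$ we use the invariance of the
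rows.
Colour the rows with two colours, one bundle after another.
When we reach a row $Z\times\{y\}$ of~$X_n$, the images of its points in~$A^-$
lie in rows that have been coloured already.
Choose its colour so that those points whose images have the opposite colour
carry at least half of $\mu_n(A^-_y)$.
Let $A'$ be the set of all $x\in A^-$ for which $x$ and $e(x)$ have different
colours, and let $C$ be the union of the rows of the first colour.
Then $F^{-1}(C)=C$ and $A'\subseteq e^{-1}[C]\mathbin\triangle(C\cap A)$, so
$A'\in\calI$ by~\eqref{eq:lift}.
Claim~\ref{cl:phi} gives
$\varphi_n(A^-\cap X_n)\le2\varphi_n(A'\cap X_n)$ for all~$n$, and hence
$A^-\in\calI$.

All three parts of~$A$ belong to~$\calI$, a contradiction.
\end{proof}

\section{Some variations and a question}\label{sec:question}

The number of non-isomorphic Borel ideals that share one quotient can be as
large as possible.

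\begin{theorem}
There are $2^{\aleph_0}$ tall $F_\sigma$ P-ideals, no two of which are
Rudin--Keisler isomorphic, whose quotients are all isomorphic by isomorphisms
with continuous liftings.
\end{theorem}

\begin{proof}
For $S\subseteq\omega$ let
$\calI_S=\{A:A\setminus X_S\in\calI\text{ and }A\cap X_S\in\calJ\}$.
This is an $F_\sigma$ P-ideal that contains all thin sets.
By Claim~\ref{cl:iso} the homeomorphism
$A\mapsto(A\setminus X_S)\cup F(A\cap X_S)$ induces an isomorphism from
$\pow(\omega)/\calI$ onto $\pow(\omega)/\calI_S$.

Let $e$ be a Rudin--Keisler isomorphism from $\calI_S$ to~$\calI_{S'}$.
By Claim~\ref{cl:bundles} we may assume that it preserves bundles.
On $X_{S'\setminus S}$ the two ideals agree with $\calI$ and~$\calJ$
respectively.
Claim~\ref{cl:nomap}, applied to the restriction of~$e$ to this set, shows that
$X_{S'\setminus S}\in\calI$, so $S'\setminus S$ is finite.
By symmetry $S\setminus S'$ is finite too.
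Now choose one~$S$ from each class modulo finite sets.
\end{proof}

\begin{remark}
In the definitions of $\calI$ and~$\calJ$ one may ask that the terms tend to
zero, rather than that they be summable.
The arguments of Section~\ref{sec:main} use only termwise inequalities with
errors $O(\eps_n)$, so they apply unchanged.
Thus statements (1)--(3) of the Main Theorem also hold for a pair of generalized
density ideals.
By Claim~\ref{cl:psi} the isomorphism~$\Phi$ is then an isometry for the metrics
given by $\limsup_n\varphi_n$ and $\limsup_n\psi_n$.
\end{remark}

Our examples say nothing against the first of the two steps described in the
Introduction, which appears in~\cite{FGVV} as a separate conjecture: that
forcing axioms give every isomorphism between Borel quotients a Borel lifting.

As for the second step, an ideal~$\calK$ is said to have the Radon--Nikodym
property if every homomorphism from $\pow(\omega)$ into $\pow(\omega)/\calK$
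with a continuous lifting has a lifting of the form $A\mapsto e^{-1}[A]$.
Our ideal~$\calI$ lacks this property, and an isomorphism witnesses the failure.
We do not know how common that is.

\begin{question}
Let $\calK$ be an analytic P-ideal without the Radon--Nikodym property.
Must there be a non-trivial isomorphism, with a continuous lifting, from some
Borel quotient onto $\pow(\omega)/\calK$?
\end{question}

\end{document}
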